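\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Que}[equation]{Question}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Pro}[equation]{Proposition}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Index}{\operatorname{Index}}
\newcommand{\dv}{\operatorname{div}}
\begin{document}

\title[A lamination theorem for arbitrary genus]{A lamination theorem for embedded minimal surfaces of arbitrary genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper is about embedded minimal surfaces of large area in a three-manifold. We show that, as long as the genus is at most a constant times the area, such a surface is close as a measure to a smooth lamination by stable minimal surfaces. No bound on the index or pointwise bound on the curvature is assumed, and the genus may tend to infinity. In particular, in a closed three-manifold without stable minimal surfaces the genus grows faster than the area.

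The problem of bounding area by genus dates from the early 1980s. Choi and Wang \cite{ChW} combined an eigenvalue estimate with the inequality of Yang and Yau \cite{YY}. They showed that, in a closed three-manifold of positive Ricci curvature, an embedded minimal surface of genus $g$ has area at most $C(g+1)$. Choi and Schoen \cite{ChS} deduced that the surfaces of each genus form a compact space.

Without the curvature assumption there is no area bound, even for fixed genus. Colding and Minicozzi \cite{CM1} found open sets of metrics with embedded minimal tori of arbitrarily large area. Colding and De Lellis \cite{CD} found examples in positive scalar curvature. In these examples the area piles up along stable surfaces.

The series \cite{CM3}, \cite{CM4} was written to describe embedded minimal surfaces of fixed genus in a three-manifold when there is no area bound. Its main result for disks is a lamination theorem, and the solution of the Calabi--Yau conjectures for embedded surfaces of finite topology, \cite{CM5}, rests on it. A basic question behind this work is the following.

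\begin{Que}\label{q:main}
Are stable surfaces the only reason that an embedded minimal surface can have large area compared with its genus?
\end{Que}

We will show that they are.

A \emph{minimal lamination} of a three-manifold $N$ is a closed set that is a disjoint union of connected minimal surfaces, the \emph{leaves}, and is locally a product of a disk with a closed subset of an interval. The disks are called \emph{plaques}. A measure $\mu$ is a \emph{measured minimal lamination} if its support is a minimal lamination and locally
\begin{equation}\label{e:product}
\mu=\int \Area|_P\; d\lambda(P)
\end{equation}
for a measure $\lambda$ on the set of plaques. The tangent planes of the leaves make $\mu$ a varifold. Our main result is the next theorem.

\begin{Thm}\label{t:main}
Let $\Sigma_j$ be properly embedded minimal surfaces in a Riemannian three-manifold $N$, and let $m_j\to\infty$. Suppose that for each compact $E\subset N$
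\begin{equation}\label{e:hyp}
\Area(\Sigma_j\cap E)+\int_{\Sigma_j\cap E}|A|^2\le C_E\, m_j .
\end{equation}
Then a subsequence of the varifolds $\Sigma_j/m_j$ converges to a measured minimal lamination of $N$. The universal cover of each leaf is stable.
\end{Thm}

The curvature term in \eqref{e:hyp} is controlled by topology. Ilmanen's local Gauss--Bonnet estimate (\cite{Il}; see also \cite{Wh}) bounds the integral of $|A|^2$ over a compact set by a constant times the sum of the area and the genus in a neighborhood. Thus \eqref{e:hyp} holds whenever area and genus are both locally $O(m_j)$.

The limit in Theorem \ref{t:main} has no singular points. This is true only for the limit measure: \cite{CD} shows that the limit as a set can be a singular lamination. The genus bound cannot be dropped, as one sees by shrinking a triply periodic minimal surface.

Since complete stable minimal surfaces in $\RR^3$ are planes, we get at once a version for arbitrary topology of the lamination theorem for disks.

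\begin{Cor}\label{c:R3}
Let $\Sigma_j\subset\RR^3$ be properly embedded minimal surfaces whose area and genus in each ball are $O(m_j)$, where $m_j\to\infty$. Then every varifold limit of $\Sigma_j/m_j$ is a superposition of parallel planes.
\end{Cor}

In the remaining results $N$ is closed and $\Sigma$ is a closed, connected, embedded minimal surface of genus $g$. For nonorientable $\Sigma$, we let $g$ be the genus of the orientable double cover. A \emph{stable leaf} will mean a complete, connected, injectively immersed minimal surface whose universal cover is stable. The next corollary answers Question \ref{q:main}.

\begin{Cor}\label{c:sub}
Suppose that $N$ contains no stable leaf. Then for every $\epsilon>0$ there is a constant $C_\epsilon$ so that every $\Sigma$ satisfies
\[
\Area(\Sigma)\le \epsilon\, g+C_\epsilon .
\]
Moreover, the surfaces of each genus form a compact space in the smooth topology.
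\end{Cor}

Thus the theorems of Choi--Wang and Choi--Schoen do not need a curvature assumption, and the linear bound is not sharp. In positive Ricci curvature the argument gives a rate.

\begin{Thm}\label{t:ricci}
If $N$ has positive Ricci curvature, then there is a constant $C$ so that every $\Sigma$ satisfies
\[
\Area(\Sigma)\le C\,\frac{g+2}{\log (g+2)} .
\]
\end{Thm}

We are not aware of an earlier sublinear bound, even in the round sphere.

For a linear bound, stable leaves of hyperbolic type may be allowed.

\begin{Cor}\label{c:linear}
Suppose that $N$ contains no stable leaf whose universal cover is conformally the sphere or the plane. Then there is a constant $C$ so that every $\Sigma$ satisfies
\[
\Area(\Sigma)+\Index(\Sigma)\le C\,(g+1).
\]
\end{Cor}

In positive scalar curvature only closed surfaces need to be excluded.

\begin{Cor}\label{c:psc}
Suppose that $N$ has positive scalar curvature, contains no stable embedded minimal sphere, and contains no embedded minimal projective plane with stable double cover. Then the conclusions of Corollaries \ref{c:sub} and \ref{c:linear} hold.
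\end{Cor}

The Finite Genus Finite Index Conjecture predicts index bounds for fixed genus when there is no stable embedded sphere. The recent preprint \cite{RP} shows that this fails on $\RR\mathbf{P}^3$, for metrics whose double cover contains a stable sphere. Corollary \ref{c:psc} gives the predicted bound in positive scalar curvature once that case is also excluded, and the bound is linear in the genus.

We do not find the optimal rate in Theorem \ref{t:ricci}. Lawson's surfaces $\xi_{k,k}$, \cite{La}, have genus $k^2$ and area comparable to $k$, so the best that one could hope for is $C\sqrt{g+1}$. Nor do we prove any new case of the Calabi--Yau conjectures in $\RR^3$, since all of our surfaces are assumed to be proper.

\vskip2mm
The starting point of the proof is a principle used in \cite{CM2} and \cite{CM5}: two disjoint sheets that have bounded curvature and lie very close together are almost stable. In \cite{CM5} the curvature bound comes from the one-sided curvature estimate, which requires a disk. We apply the principle only where the curvature happens to be bounded, and show that the rest of the surface disappears in the limit. There are three steps.
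\begin{enumerate}
\item Outside a set of area at most about $r^2m_j$, the surface is smooth on the scale $r$ and has a close neighboring sheet on each side. Hence the remaining set has small capacity, and the surface is almost stable away from it.
\item The limit measure is carried by smooth stable leaves, which might be incomplete. We make these leaves as large as possible and follow the geodesics that leave their metric boundary.
\item If such geodesics spread linearly from the boundary, then they come from a removable puncture, which contradicts maximality. If they do not, then all the area near the boundary is produced by negative curvature, which contradicts stability. So there is no boundary.
\end{enumerate}

Area bounds in positive scalar curvature were proved under an \emph{index} bound by Chodosh, Ketover and Maximo \cite{CKM}. For limits with bounded \emph{genus}, the structure theory is in \cite{CM3}, \cite{CM4}. Meeks, P\'erez and Ros \cite{MPR} proved removable singularity theorems for laminations with countable singular sets. In our setting nothing is known in advance about the singular set, and the proof does not use these results.

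Several ideas are borrowed. The slow growth of the separation between the turns of a multi-valued graph, used in Lemma \ref{l:cone}, comes from \cite{CM3}; see also \cite{MPR}. The test function in the last step is Pogorelov's, \cite{Po}, with the distance from a point replaced by the distance from the boundary. Studying a large surface from a typical point is in the spirit of Benjamini and Schramm \cite{BS}.

\vskip2mm
Intrinsic and extrinsic balls are denoted by $\cB_r(p)$ and $B_r(x)$. A minimal surface has second fundamental form $A$, Gauss curvature $K$, and local unit normal $\mathbf n$. We set
\[
Q=|A|^2+\Ric(\mathbf n,\mathbf n),\qquad K^-=\max(-K,0).
\]
By the Gauss equation, $K\le C$ and $K^-\le |A|^2/2+C$ on compact subsets of $N$.

Throughout, $E\subset N$ is compact and $E'$ is a compact neighborhood of $E$. Constants $C$ and $c$, and the meaning of ``small'', depend on $N$, $E$, $E'$ and the constants in \eqref{e:hyp}. When $N$ is closed, take $E=E'=N$. In Section \ref{s:proof} we apply estimates on slightly larger compact sets without comment.

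\section{Theorem \ref{t:main} and the leaves of the limit}

Theorem \ref{t:main} follows from the next proposition and a curvature estimate of Schoen. Let $\mu_j$ be the area measure of $\Sigma_j$ divided by $m_j$.

A \emph{box} is a coordinate cylinder $D\times I\subset N$ together with a Borel set of disjoint minimal graphs over the disk $D$. These graphs, also called plaques, are required to have small gradient, to satisfy a common curvature bound, and to lie in the middle half of the cylinder.

\begin{Pro}\label{p:main}
Under the hypotheses of Theorem \ref{t:main}, after passing to a subsequence, $\mu_j$ converges to a measure $\mu$. This measure is carried by a family $\cF$ of disjoint, connected, injectively immersed minimal surfaces with the following properties.
\begin{enumerate}
\item[(a)] Each member of $\cF$ has stable universal cover, and each divergent path of finite length in it leaves every compact subset of $N$.
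\item[(b)] In a box whose plaques lie in members of $\cF$, the restriction of $\mu$ to the union of the plaques has the form \eqref{e:product}.
\item[(c)] Let $\Phi$ be a bounded continuous function of a point, a tangent plane and a real number, with compact support in the point. Then
\[
\int \Phi(x,T_x\Sigma_j,K)\,d\mu_j\to\int \Phi(x,T_x\cF,K)\,d\mu .
\]
\end{enumerate}
\end{Pro}

The estimate that we need is the following.

\begin{Lem}\label{l:schoen}
\cite{Sc} Let $r$ be small and let $x\in E$ be a point of an immersed minimal surface with stable universal cover. If the closed ball $\overline{\cB}_r(x)$ is compact, then $|A|(x)\le C/r$.
\end{Lem}

\begin{proof}
(of Theorem \ref{t:main}, assuming Proposition \ref{p:main}). By (a) and Lemma \ref{l:schoen}, the members of $\cF$ have uniformly bounded curvature on each compact set. They are disjoint, so near any point they are graphs over a common disk. The Harnack inequality for differences of these graphs shows that the closure of their union is a minimal lamination.

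By (b), the support $\cL$ of $\mu$ is a union of leaves of this lamination and $\mu$ has the form \eqref{e:product}. By (c), the varifolds converge. Finally, a compact disk in the universal cover of a leaf of $\cL$ is a smooth limit of immersed disks in members of $\cF$. These disks are stable, and so is their limit.
\end{proof}

The proposition also controls the Euler characteristic. Suppose that $N$ is closed. Choose $M$ with $|K|\le M$ on $\cL$, and with $K\le M$ on every minimal surface in $N$. Apply (c) to the truncation of $K$ at $\pm M$. On $\Sigma_j$ this truncation is at least $K$, so Gauss--Bonnet gives
\begin{equation}\label{e:euler}
\limsup_{j\to\infty}\frac{2\pi\chi(\Sigma_j)}{m_j}\le\int K\,d\mu .
\end{equation}

The proof of Proposition \ref{p:main} occupies the next two sections.

\section{Estimates for a single surface}

In this section $\Sigma$ is any properly embedded minimal surface in $N$, and
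\[
T=\int_{\Sigma\cap E'}(1+|A|^2).
\]

\subsection{The curvature scale}

Let $s(p)$ be the supremum of the radii $r\le1$ for which $\overline{\cB}_r(p)$ is compact and $|A|\le1/r$ on it. Intrinsic balls in $\Sigma$ can have very large area. The next lemma holds nevertheless, because large area forces large total curvature.

\begin{Lem}\label{l:s}
For small $r$ we have $\Area(E\cap\{s<r\})\le Cr^2\,T$.
\end{Lem}

\begin{proof}
Let $H$ be the set of points of $\Sigma$ within distance $r$ of $E$ at which $|A|\ge1/r$. Choose a maximal subset $Z\subset H$ whose points are at intrinsic distance at least $r$ from each other.

The small total curvature estimate of \cite{ChS}, whose point-picking proof applies to intrinsic balls, gives $\int_{\cB_{r/2}(z)}|A|^2\ge c$ for each $z\in Z$. These balls are disjoint, so $\#Z\le CT$.

The set $E\cap\{s<r\}$ lies in the intrinsic $2r$-neighborhood $U$ of $Z$. Parametrize $U$ by the geodesics leaving $Z$, each stopped when it ceases to minimize the distance to $Z$. The area element $J\,dt\,d\theta$ satisfies $J(0)=0$, $J'(0)=1$ and $J''=-KJ$. Hence
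\[
J(t)\le t\Big(1+\int_0^tK^-J\Big).
\]
Integrating gives
\[
\Area(U)\le 2r^2\Big(2\pi\,\#Z+\int_UK^-\Big)\le Cr^2\,T. \qedhere
\]
\end{proof}

\subsection{The gap scale}

Follow the two normal geodesics from $p\in\Sigma$ until they first meet $\Sigma$ again. Call their lengths $w_+(p)$ and $w_-(p)$. These lie in $(0,\infty]$ and are defined up to order.

Fix a small $\omega>0$. Let $b(p)$ be the supremum of the radii $r\le1$ for which $\overline{\cB}_r(p)$ is compact, $w_\pm$ are smooth on $\cB_r(p)$, and
\begin{equation}\label{e:b}
|A|\le 1/r,\qquad w_\pm\le\omega,\qquad |\nabla\log w_\pm|\le 1/r\qquad\text{on }\cB_r(p).
\end{equation}
Set $b(p)=0$ if there is no such radius. The function $b$ is $1$-Lipschitz on $\Sigma$.

\begin{Lem}\label{l:b}
For small $r\ge\omega$ we have
\[
\Area(E\cap\{b<r\})\le C\,(r^2\,T+1/\omega).
\]
\end{Lem}

\begin{proof}
Fix a large constant $L$ and a point $x\in E$, and use normal coordinates at $x$. Call a component of $\Sigma\cap B_{Lr}(x)$ a \emph{sheet} if it meets $B_{10r}(x)$ and contains a point with $s\ge L^2r$.

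Each sheet is a graph with gradient $O(1/L)$ over some plane. The sheets are disjoint and all meet $B_{10r}(x)$, so these planes make angles $O(1/L)$ with each other. Hence the sheets contain graphs
\[
f_1<\dots<f_k
\]
with gradient $O(1/L)$ over a common disk $D_{Lr/2}$. By the Harnack inequality and the gradient estimate, the separation between two of them has logarithmic gradient $O(1/(Lr))$ over $D_{Lr/4}$. This holds whether the separation is measured vertically or along the normal.

Call the slab between $f_i$ and $f_{i+1}$ \emph{thin} if its height over the center is at most $\omega/4$. Call it \emph{empty} if it contains no point of $\Sigma$ over $D_{3r}$. A point $p\in\Sigma\cap B_r(x)$ with $s(p)\ge L^2r$ lies on a sheet. Suppose that there is a thin empty slab on each side of this sheet. Then the normal geodesics from $\cB_r(p)$ first return on the two neighboring sheets, and \eqref{e:b} holds if $L$ is large. So $b(p)\ge r$.

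We count the sheets meeting $B_r(x)$ for which this fails. There are two extreme sheets. The heights of the slabs add up to at most $Cr$, so at most $Cr/\omega$ slabs are not thin.

Next consider a thin slab adjacent to a sheet that meets $B_r(x)$, and suppose that it contains a point $q\in\Sigma$ over $D_{3r}$. Then $q\in B_{10r}(x)$. The component of $\Sigma\cap B_{Lr}(x)$ through $q$ is not a sheet, so $s<L^2r$ on it. The component of $\Sigma\cap B_r(q)$ through $q$ stays in the slab and, by monotonicity, has area at least $r^2$. Since the slabs are disjoint, the number of such slabs is at most
\[
r^{-2}\Area\big(B_{Lr}(x)\cap\{s<L^2r\}\big).
\]

Each sheet has area at most $Cr^2$ in $B_r(x)$. Therefore
\[
\Area\big(B_r(x)\cap\{b<r\}\big)\le C\Area\big(B_{Lr}(x)\cap\{s<L^2r\}\big)+Cr^3/\omega .
\]
Cover $E$ by at most $Cr^{-3}$ balls $B_r(x)$ such that the balls $B_{Lr}(x)$ have bounded overlap. Summing and applying Lemma \ref{l:s} on a slightly larger compact set gives the claim.
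\end{proof}

\subsection{Almost stability}

On the open set $\{b>0\}$ define
\[
Y=\tfrac12\,\nabla(\log w_++\log w_-).
\]
This does not depend on a choice of normal.

\begin{Lem}\label{l:Y}
Let $\delta$ be small and $\omega\le\delta^2$. On $E\cap\{b\ge\delta\}$ we have $|Y|\le1/\delta$ and
\begin{equation}\label{e:Y}
\dv Y+|Y|^2+Q\le C\omega\,\delta^{-3}.
\end{equation}
Furthermore, there is a Lipschitz function $\eta:\Sigma\to[0,1]$ that vanishes on $\{b\le\delta\}$ and satisfies
\begin{equation}\label{e:eta}
\int_{\Sigma\cap E}(1-\eta^2)\le C\Big(\delta T+\frac1\omega\Big),\qquad
\int_{\Sigma\cap E}|\nabla\eta|^2\le C\Big(\frac{T}{|\log\delta|}+\frac1{\omega\delta^2}\Big).
\end{equation}
\end{Lem}

\begin{proof}
Let $w$ be $w_+$ or $w_-$. Its normal graph lies in $\Sigma$ and so is minimal. By \eqref{e:b} and interior estimates, $|\nabla w|\le w/\delta$ and $|\nabla^2w|\le Cw/\delta^2$. The minimal graph equation differs from its linearization by quadratic terms, so
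\[
|\Delta w+Qw|\le Cw^2\delta^{-3}.
\]
Dividing by $w$ gives \eqref{e:Y} for $\nabla\log w$. The left side of \eqref{e:Y} is convex in $Y$, so the inequality also holds for the average.

Let $\eta$ be $0$ where $b\le\delta$, be $1$ where $b\ge\sqrt\delta$, and be linear in $\log b$ in between. The first bound in \eqref{e:eta} is Lemma \ref{l:b} with $r=\sqrt\delta$. For the second, note that
\[
|\nabla\eta|\le \frac{2}{b\,|\log\delta|}.
\]
By Lemma \ref{l:b}, the integral of $b^{-2}$ over $E\cap\{r\le b<2r\}$ is at most $C(T+r^{-2}/\omega)$. Summing over the dyadic values of $r$ between $\delta$ and $\sqrt\delta$ finishes the proof.
\end{proof}

\subsection{The proof of Theorem \ref{t:ricci}}

For a closed surface of genus $g$ in a closed manifold, the Gauss equation and Gauss--Bonnet give
\begin{equation}\label{e:GB}
T\le C\,(\Area(\Sigma)+g).
\end{equation}

\begin{proof}
(of Theorem \ref{t:ricci}). Set $a=\Area(\Sigma)$. We may assume that $a$ is large. Take $\delta=a^{-1/10}$ and $\omega=\delta^4$. Multiply \eqref{e:Y} by $\eta^2$, integrate by parts, and use
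\[
2\eta\langle Y,\nabla\eta\rangle\le\eta^2|Y|^2+|\nabla\eta|^2 .
\]
This gives
\[
\int Q\,\eta^2\le\int|\nabla\eta|^2+C\delta a .
\]
Since $Q\ge c>0$, it follows from \eqref{e:eta} that
\[
c\,a\le C\Big(\frac{T}{\log a}+a^{6/10}+a^{9/10}\Big).
\]
Hence $a\log a\le CT$ for large $a$, and then $a\log a\le Cg$ by \eqref{e:GB}. If $a\ge\sqrt{g+2}$, this gives the stated bound. If $a<\sqrt{g+2}$, the bound is trivial.
\end{proof}

\section{The proof of Proposition \ref{p:main}}\label{s:proof}

We apply the previous section to $\Sigma_j$ with $\omega=m_j^{-1/2}$. Thus $\omega\to0$ and $1/\omega=o(m_j)$. Pass to a subsequence with $\mu_j\to\mu$. The parameter $\delta$ will always be small and rational. This allows us to pass to further subsequences for all $\delta$ at once.

\subsection{Leaves}

The pointed disks $\cB_{c\delta}(p)\subset\Sigma_j$ with $b(p)\ge\delta$ are small graphs, and they form a locally precompact family in the smooth topology. We may assume that these families converge in the Hausdorff sense as $j\to\infty$. Call the members of the limiting families \emph{limit disks}. Let $G_\delta$ be the closed set of centers of the limit disks obtained from $\delta$. Lemma \ref{l:b} gives
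\begin{equation}\label{e:G}
\mu(E\setminus G_\delta)\le C\delta^2 .
\end{equation}
Each limit disk is a limit along the whole sequence, and the $\Sigma_j$ are embedded. So two limit disks never intersect transversally.

Call an open embedded minimal disk \emph{admissible} if each of its points, outside a set of one-dimensional Hausdorff measure zero, has a neighborhood in the disk that is contained in a limit disk.

Two distinct germs of minimal surfaces through the same point intersect transversally along a curve. For admissible disks, almost every point of such a curve would be a transverse intersection of limit disks. Therefore two admissible disks through the same point agree near that point.

It follows that the admissible disks fit together into disjoint, connected, injectively immersed minimal surfaces. In this section we call these the \emph{leaves}. The exceptional set in the definition makes the leaves maximal, in the sense that they have no removable punctures.

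The admissible graphs over a given disk, with given bounds, form a Borel subset of a compact space of graphs. Any two of them are disjoint. So the union of the leaves is covered by countably many boxes of admissible plaques, and from now on a box will mean one of this kind.

For $x$ in a leaf, let $d(x)$ be the supremum of the radii $r\le1$ for which the closed intrinsic ball of radius $r$ about $x$ in that leaf is compact. Set $d=0$ off the leaves. Where $0<d<1$, the function $d$ is the distance to the metric boundary of the leaf. Since $d\ge c\delta$ on $G_\delta$, \eqref{e:G} gives
\begin{equation}\label{e:d}
\mu(E\cap\{d<t\})\le Ct^2 .
\end{equation}
In particular, $\mu$ is carried by the leaves. Our goal is to show that $d$ is locally bounded away from zero almost everywhere.

\subsection{The transverse measure and stability}

\begin{Lem}\label{l:measure}
In each box, the restriction of $\mu$ to the union of the plaques has the form \eqref{e:product}. The function $|A|$ is locally in $L^2(\mu)$. There is a Borel vector field $Y$, tangent to the leaves and locally in $L^2(\mu)$, such that
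\begin{equation}\label{e:Ylim}
\dv Y+|Y|^2+Q\le0
\end{equation}
weakly on $\lambda$-almost every plaque of each box. Part (c) of Proposition \ref{p:main} holds with the tangent planes and curvature of the leaves.
\end{Lem}

\begin{proof}
Fix $\delta$, and let $\eta_j$ and $Y_j$ be given by Lemma \ref{l:Y} on $\Sigma_j$. We may assume that
\[
\eta_j^2\,\mu_j\to\nu_\delta,\qquad \eta_j^2\,Y_j\,\mu_j\to Y_\delta\,\nu_\delta,\qquad |\nabla\eta_j|^2\,\mu_j\to\kappa_\delta .
\]
Here $\nu_\delta\le\mu$ is supported on $G_\delta$, and $|Y_\delta|\le1/\delta$. By \eqref{e:eta},
\begin{equation}\label{e:small}
(\mu-\nu_\delta)(E)\le C\delta,\qquad \kappa_\delta(E)\le C/|\log\delta| .
\end{equation}

If $b(p_j)\ge\delta$ and $p_j\to x$, then $\Sigma_j$ near $p_j$ converges smoothly to the leaf through $x$. So the tangent planes and the functions $K$ and $Q$ converge to those of the leaf, and these are continuous on $G_\delta$. Together with \eqref{e:small}, this gives (c). It also shows that $Y_\delta$ is tangent to the leaves.

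Let $X$ be a smooth vector field supported in $E$. Minimality gives $\int\dv_{\Sigma_j}(\eta_j^2X)=0$. By Cauchy--Schwarz and \eqref{e:small},
\begin{equation}\label{e:first}
\Big|\int\dv X\,d\nu_\delta\Big|\le C\,|\log\delta|^{-1/2}\sup|X| .
\end{equation}
Here and below, $\dv$ and $\nabla$ are taken along the leaves.

Next let $f\ge0$ be smooth and supported in $E$, and let $0<\epsilon<1$. Multiply \eqref{e:Y} by $\eta_j^2f$, integrate by parts, and use
\[
2\eta_j\langle Y_j,\nabla\eta_j\rangle\le\epsilon\,\eta_j^2|Y_j|^2+\epsilon^{-1}|\nabla\eta_j|^2 .
\]
Letting $j\to\infty$ and using the convexity of $|Y|^2$, we get
\begin{equation}\label{e:second}
\int\big(Q+(1-\epsilon)|Y_\delta|^2\big)f\,d\nu_\delta\le\int\langle Y_\delta,\nabla f\rangle\,d\nu_\delta+\epsilon^{-1}\int f\,d\kappa_\delta .
\end{equation}

Take $\epsilon=1/2$ and let $f$ be the square of a cutoff function. Then \eqref{e:second} bounds $|A|$ and $Y_\delta$ locally in $L^2(\nu_\delta)$, independently of $\delta$. Write $\nu_\delta=u_\delta\,\mu$. We have $0\le u_\delta\le1$, and $u_\delta\to1$ locally in $L^1(\mu)$. Hence $|A|$ is locally in $L^2(\mu)$. Along a sequence $\delta\to0$, the fields $u_\delta Y_\delta$ converge weakly in $L^2_{\rm loc}(\mu)$ to a tangent field $Y$.

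We now localize to plaques. Fix a box, and suppose that $X$ and $f$ are supported in its open cylinder. Let $F$ be the union of a compact set of its plaques, and let $\varrho$ be the coordinate distance to $F$. Mollify
\[
\max\big(0,\min(1,2-\varrho/h)\big)
\]
on the scale $h/10$ to get a smooth function $\chi_h$. It equals $1$ near $F$ and vanishes where $\varrho\ge3h$. Its coordinate gradient at a point $x$ is an average of vectors of length at most $1/h$, each normal to a plaque at a point within $Ch$ of $x$.

Suppose that $x\in G_\delta$ lies in the support of $X$ or $f$. The limit disk centered at $x$ does not cross these plaques. By the Harnack inequality, it makes an angle $O(h)$ with each of them, with a constant depending on $\delta$ and the box. Thus the derivative of $\chi_h$ along the leaf is bounded independently of $h$. At each fixed $x$, it vanishes once $h$ is small.

Apply \eqref{e:first} to $\chi_hX$ and \eqref{e:second} to $\chi_hf$, and let $h\to0$. By dominated convergence, both inequalities hold with $\nu_\delta$ restricted to $F$. Now let $\delta\to0$ and then $\epsilon\to0$. By \eqref{e:small} and weak lower semicontinuity,
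\[
\int_F\dv X\,d\mu=0,\qquad \int_F(Q+|Y|^2)f\,d\mu\le\int_F\langle Y,\nabla f\rangle\,d\mu .
\]

These statements hold for every compact set of plaques. So, when $\mu$ is disintegrated over the plaques, they hold for almost every conditional measure. By the first statement and the constancy theorem, the conditional measure is a constant multiple of area. This is \eqref{e:product}. The second statement then becomes \eqref{e:Ylim}.
\end{proof}

The measures $\lambda$ of the different boxes all come from $\mu$. So they are preserved by sliding along leaves from one box to another, and they form a transverse invariant measure. We will use its standard consequences.
\begin{itemize}
\item A $\mu$-null set meets almost every leaf in a set of area zero.
\item A Borel family $\sigma$ of measures on the leaves can be integrated against $\lambda$. This gives a measure on $N$, which we denote by the same letter. Area gives $\mu$.
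\item For a Borel function $\Psi\ge0$ on pairs of points in the same leaf, we have the mass transport formula
\begin{equation}\label{e:mtp}
\int\Big(\int\Psi(x,y)\,d\sigma(y)\Big)d\mu(x)=\int\Big(\int\Psi(x,y)\,d\Area(x)\Big)d\sigma(y).
\end{equation}
The inner integrals are over a leaf.
\end{itemize}
To check \eqref{e:mtp}, split the pairs into countably many pieces on which $x$ and $y$ lie in corresponding plaques of two boxes, and apply Fubini's theorem.

Inequality \eqref{e:Ylim} holds on almost every leaf and lifts to the universal cover. Multiplying by the square of a test function shows that this cover is stable. We discard the remaining leaves. By Lemma \ref{l:schoen},
\begin{equation}\label{e:Ad}
|A|\le C/d\qquad\text{on }E .
\end{equation}

It follows from \eqref{e:Ad} that $E\cap\{d\ge t\}$ is covered by finitely many boxes for each $t>0$. Using a partition of unity on $N$, we may therefore integrate by parts with respect to $\mu$ whenever the integrand vanishes off such a set. In particular, \eqref{e:Ylim} gives
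\begin{equation}\label{e:stab}
\int Q\,\phi^2\,d\mu\le\int|\nabla\phi|^2\,d\mu
\end{equation}
for each bounded Borel function $\phi$ that is uniformly Lipschitz along the leaves and vanishes off $E\cap\{d\ge t\}$.

The restriction to $\{d\ge t\}$ can be removed. Indeed, by \eqref{e:d}, the logarithmic cutoff in $d$ between $t$ and $\sqrt t$ has energy $O(1/|\log t|)$. Thus \eqref{e:stab} holds for every such $\phi$ that vanishes off $E$.

\subsection{Rays from the boundary}

Fix a small $t_0>0$. On each leaf, $d$ is a distance function on $\{0<d<2t_0\}$. So it is locally semiconcave there, and $|\nabla d|=1$ almost everywhere.

A \emph{ray} is a maximal unit speed geodesic $\gamma:(0,\ell)\to\{0<d<2t_0\}$ with $d(\gamma(t))=t$. Every point of this region lies on a ray, and almost every point lies on exactly one.

We use polar coordinates along the rays. There is a $\sigma$-finite measure $d\gamma$ on the set of rays, and on each ray a positive solution $J$ of $J''+KJ=0$, such that
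\begin{equation}\label{e:polar}
\int_{\{0<d<2t_0\}}f\,d\mu=\int\!\!\int_0^{\ell}f(\gamma(t))\,J(t)\,dt\,d\gamma .
\end{equation}
On a single leaf this is the usual formula for the normal exponential map of the level curves of a distance function. In that formula $J'/J$ is the absolutely continuous part of $\Delta d$, and the singular part of $\Delta d$ is nonpositive.

To get \eqref{e:polar} for $\mu$, divide the rays into countably many Borel classes, each crossing some fixed level of $d$. On each class, $d\gamma$ is arclength on that level integrated against $\lambda$. From now on we consider the rays near $E$.

By \eqref{e:polar} and Lemma \ref{l:measure}, $\int_0^\ell(1+|A|^2)J\,dt$ is finite on almost every ray. Hence $J''$ is integrable and $J$ is $C^1$ up to $t=0$. Fatou's lemma and \eqref{e:d} give
\[
\int J(0)\,d\gamma\le\liminf_{t\to0}\,t^{-1}Ct^2=0 .
\]
So on almost every ray $J(0)=0$, $J'(0)\ge0$, and
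\begin{equation}\label{e:J}
J(t)=J'(0)\,t-\int_0^t(t-\tau)\,K J\,d\tau .
\end{equation}

On a punctured plane, $A=0$ and $\log d$ is harmonic. We measure the deviation from this model by
\[
\sigma=|\Delta\log d|+|A|^2\Area ,
\]
where the first term is the total variation of the measure $\Delta\log d$ on the leaves.

\begin{Lem}\label{l:sigma}
We have $\sigma(E\cap\{0<d<t_0\})<\infty$.
\end{Lem}

\begin{proof}
The curvature term is finite by Lemma \ref{l:measure}. The singular part of $\Delta\log d$ is nonpositive. Along a ray, its absolutely continuous part multiplied by $J$ equals $(J/t)'$. Moreover,
\[
t^2\,(J/t)'=tJ'-J=-\int_0^t\tau\,KJ\,d\tau\le\int_0^t\tau\,K^-J\,d\tau .
\]
Dividing by $t^2$ and integrating shows that the positive part of $(J/t)'$ has integral at most $\int_0^\ell K^-J$. By \eqref{e:polar}, the positive part of $\Delta\log d$ has locally finite mass.

Let $\zeta$ be a smooth cutoff on $N$ that equals $1$ on $E$. Let $\chi$ equal $1$ on $[2t,t_0]$, vanish off $[t,3t_0/2]$, and be linear in between. Then
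\[
\int\zeta\,\chi(d)\,\Delta\log d=-\int\big\langle\nabla(\zeta\,\chi(d)),\nabla d\big\rangle\,d^{-1}\,d\mu .
\]
By \eqref{e:d}, the right side is bounded as $t\to0$. Hence the negative part also has finite mass.
\end{proof}

\subsection{Conical boundary points are removable}

\begin{Lem}\label{l:cone}
On almost every ray, $J'(0)=0$.
\end{Lem}

\begin{proof}
For $\Lambda>0$, let $W_\Lambda(x)$ be the ball of radius $\Lambda$ about $x$ in its leaf, for the induced metric multiplied by $d^{-2}$. On this ball, $d$ is within a factor $e^{\Lambda}$ of $d(x)$. By \eqref{e:Ad}, its area in the induced metric is at most $C_\Lambda d(x)^2$.

The relation $y\in W_\Lambda(x)$ is symmetric. So \eqref{e:mtp} and Lemma \ref{l:sigma} show that
\[
f(x)=d(x)^{-2}\,\sigma(W_\Lambda(x))
\]
is $\mu$-integrable over the points near $E$ with $d<e^{-\Lambda}t_0$. Therefore, on almost every ray, $f(\gamma(t))J(t)$ is integrable near $t=0$ for every integer $\Lambda$.

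Fix such a ray, and suppose that $J'(0)>0$. Then $\sigma(W_\Lambda(\gamma(t)))/t$ is integrable near $0$. Since $W_\Lambda(\gamma(t))\subset W_{\Lambda+1}(\gamma(t'))$ for $t'\in[t/2,t]$, it follows that
\begin{equation}\label{e:tozero}
\sigma\big(W_\Lambda(\gamma(t))\big)\to0\qquad\text{as }t\to0,\text{ for every }\Lambda .
\end{equation}
Let $x_0\in N$ be the limit of $\gamma(t)$ as $t\to0$. We will show that the leaf extends smoothly across $x_0$.

Take any sequence $t_i\to0$ and rescale by $1/t_i$. By \eqref{e:Ad}, a subsequence of the leaves, based at $\gamma(t_i)$, converges smoothly on the sets $W_\Lambda$ to an immersed minimal surface in $\RR^3$. The rescaled distance functions converge to a positive function $d_\infty$. The limit surface is complete in the induced metric multiplied by $d_\infty^{-2}$. By semiconcavity, $|\nabla d_\infty|=1$ almost everywhere.

By \eqref{e:tozero}, the limit is contained in a plane and $\log d_\infty$ is harmonic. Locally write $\log d_\infty=\operatorname{Re}\psi$ with $\psi$ holomorphic. Then $|(e^\psi)'|=1$, so $e^{\psi}$ is a Euclidean coordinate and $d_\infty$ is the distance to a point of the plane. By completeness, the limit is a covering of the plane punctured at that point. The ray converges to a radial line. Since $\gamma(\epsilon t_i)$ is within $\epsilon t_i$ of $x_0$ for every $\epsilon>0$, the puncture is the limit of $x_0$.

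Thus, for small $t$, the leaf near $\gamma(t)$ is a multi-valued graph over an annulus centered at $x_0$, in a plane that may depend on $t$. As $t\to0$, its gradient tends to zero. The ratio of the radii of the annulus and the number of turns that we can follow both tend to infinity.

Let $\beta(t)$ be the signed normal distance from $\gamma(t)$ to the next turn in a fixed direction. Then $\beta(t)=o(t)$. Since the leaf is injectively immersed, consecutive turns either coincide or are disjoint. Which of these occurs is locally constant in $t$.

Suppose that the turns are disjoint. Their separation is then a solution of one sign of a linear elliptic equation. After rescaling, this equation converges to Laplace's equation on the universal cover of the punctured plane. That cover is conformally $\mathbf C$, so it has no nonconstant positive harmonic function. The Harnack inequality and elliptic estimates therefore give
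\[
t\,\beta'(t)/\beta(t)\to0 .
\]
Hence $|\beta(t)|\ge\sqrt t$ for small $t$, which contradicts $\beta(t)=o(t)$.

So the turns coincide, and the graphs join up to form an annulus in the leaf that converges to $x_0$. Its part at distance about $t$ from $x_0$ is a single graph with small gradient. It therefore has finite area, has area density one at $x_0$, and is conformally a punctured disk near $x_0$.

By the removable singularity theorem of Sacks and Uhlenbeck \cite{SU}, its conformal harmonic parametrization extends smoothly across the puncture. There is no branch point, since the density is one. Adding $x_0$ thus gives a smooth minimal disk, and a neighborhood of $x_0$ in this disk is admissible.

Consequently $x_0$ belongs to the leaf, and $\gamma(t)\to x_0$ within the leaf. This is impossible, because $d(x_0)>0$ while $d(\gamma(t))=t$.
\end{proof}

\subsection{There is no boundary}

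\begin{proof}
(of Proposition \ref{p:main}). Let $R\ge0$ be a smooth function on $N$ supported in $E$. Suppose that its ambient gradient has length at most $1/10$ and that $R\le R_0$, where $R_0<t_0$ is small. Set
\[
\phi=\max(R-d,0),\qquad a=\mu(\{\phi>0\}).
\]
We will show that $a=0$.

Along a ray, $R-d$ decreases at a rate of at least $9/10$. So $\phi$ is positive on an initial interval $(0,t_1)$ of the ray, possibly empty, and there
\[
t_1-\tau\le\tfrac{10}{9}\,\phi(\gamma(\tau)).
\]
By Lemma \ref{l:cone} and \eqref{e:J}, we have $J(t)\le\int_0^t(t-\tau)K^-J\,d\tau$ on almost every ray. Hence
\[
\int_0^{t_1}J\,dt\le\frac12\int_0^{t_1}(t_1-\tau)^2K^-J\,d\tau\le\frac{50}{81}\int_0^{t_1}\phi^2K^-J\,d\tau .
\]
Integrating over the rays and using the Gauss equation gives
\begin{equation}\label{e:up}
a\le\frac{25}{81}\int|A|^2\phi^2\,d\mu+CR_0^2\,a .
\end{equation}

On the other hand, $|\nabla\phi|\le11/10$ on $\{\phi>0\}$, and $\nabla\phi=0$ almost everywhere else. So \eqref{e:stab} gives
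\begin{equation}\label{e:down}
\int|A|^2\phi^2\,d\mu\le\Big(\frac{121}{100}+CR_0^2\Big)a .
\end{equation}
Combining \eqref{e:up} and \eqref{e:down}, we get $a\le(2/5+CR_0^2)\,a$. The number $a$ is finite, so $a=0$ when $R_0$ is small.

Thus $d\ge R$ almost everywhere. Since $d$ is continuous along the leaves, $d\ge R$ at every point of almost every leaf. Apply this to a sequence of functions $R$ whose positivity sets exhaust $N$. We conclude that, on almost every leaf, $d$ has a positive lower bound on each compact subset of $N$.

Let $\cF$ be the family of these leaves. Along a divergent path of finite length in a leaf, $d$ tends to zero. Such a path must therefore leave every compact set. Together with the stability shown above, this gives (a). Parts (b) and (c) are contained in Lemma \ref{l:measure}.
\end{proof}

\section{The proofs of the corollaries}

\subsection{Euclidean space}

\begin{proof}
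(of Corollary \ref{c:R3}). By Ilmanen's estimate, Theorem \ref{t:main} applies. The universal cover of each leaf is a complete stable minimal surface in $\RR^3$, and hence is a plane, \cite{FS}. Disjoint planes are parallel.
\end{proof}

\subsection{Manifolds without stable leaves}

For the rest of the paper $N$ is closed. Suppose that $\Sigma_j$ are closed embedded minimal surfaces with
\[
m_j=\Area(\Sigma_j)\to\infty,\qquad g_j=O(m_j).
\]
Then \eqref{e:hyp} follows from \eqref{e:GB}. The limit $\mu$ in Theorem \ref{t:main} is a probability measure, so its support $\cL$ is nonempty. Each leaf of $\cL$ is a stable leaf in the sense of the introduction.

\begin{proof}
(of Corollary \ref{c:sub}). If the inequality fails for some $\epsilon$, then there is a sequence with $m_j\to\infty$ and $g_j\le m_j/\epsilon$. As we have just seen, this produces a stable leaf, which is a contradiction.

In particular, the surfaces of a given genus have bounded area. We now use the compactness theorem for bounded area and genus (\cite{ChS}, \cite{Wh}). Any sequence of such surfaces has a subsequence converging to a closed embedded minimal surface. Either the convergence is smooth with multiplicity one, or the two-sided cover of the limit is stable. The second case is excluded by hypothesis.
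\end{proof}

\subsection{The linear bound}

\begin{proof}
(of Corollary \ref{c:linear}). Suppose that $m_j/(g_j+1)\to\infty$. Then $\chi(\Sigma_j)\ge-2g_j=-o(m_j)$, so \eqref{e:euler} gives
\begin{equation}\label{e:nonneg}
\int K\,d\mu\ge0 .
\end{equation}

By hypothesis, every leaf of the compact lamination $\cL$ is conformally hyperbolic. After passing to a double cover, we may assume that the leaves are coherently oriented. Candel's uniformization theorem \cite{Ca} then says that the complete conformal metrics of curvature $-1$ on the leaves are obtained by multiplying the induced metric by $e^{2\varphi}$, where $\varphi$ and its derivatives along the leaves are continuous on $\cL$.

Since $K=\Delta\varphi-e^{2\varphi}$, integrating by parts using \eqref{e:product} gives
\[
\int K\,d\mu=-\int e^{2\varphi}\,d\mu<0 .
\]
This contradicts \eqref{e:nonneg} and proves the area bound.

Ejiri and Micallef \cite{EM} showed that a closed orientable immersed minimal surface in $N$ has index at most a constant times the sum of its area and its genus. Applying this to $\Sigma$, or to its orientable double cover, gives the index bound.
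\end{proof}

\subsection{Positive scalar curvature}

\begin{proof}
(of Corollary \ref{c:psc}). When the scalar curvature has a positive lower bound, stable minimal disks have bounded intrinsic radius (\cite{SY}, \cite{GL}). Hence the universal cover of a stable leaf is compact, and so is a sphere. The leaf is then a stable embedded sphere, or an embedded projective plane with stable double cover. Both have been excluded. Therefore $N$ contains no stable leaf, and Corollaries \ref{c:sub} and \ref{c:linear} apply.
\end{proof}

\end{document}
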